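# Self-similar Cantor sets of positive length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct self-similar subsets of the real line with positive Lebesgue measure and empty interior. This settles the one-dimensional case of a question of Peres and Solomyak. The examples are explicit and have rational parameters. For instance, let $n$ be a large even integer that is not a power of $2$. The attractor of $x\mapsto x/2$ and $x\mapsto (x+j)/n$, $0\le j\le n-2$, is then a Cantor set of measure $1-o(1)$. We also construct absolutely continuous self-similar measures supported on Cantor sets, with density in $L^r$ for any prescribed $r<\infty$.

## 1. Introduction

A *self-similar set* is the attractor $K=\bigcup_i S_i(K)$ of a finite family of contracting similarities of $\mathbb R^d$. Given positive probabilities $\pi_i$, the *self-similar measure* is the probability measure with $\mu=\sum_i\pi_i\,(S_i)_*\mu$; its support is $K$ [Hu]. A *Cantor set* is a non-empty, compact, perfect, totally disconnected set. We write $\mathcal L$ for Lebesgue measure.

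Peres and Solomyak [PS] asked whether a self-similar set can have positive Lebesgue measure and empty interior. On the line, this asks whether a self-similar Cantor set can have positive length.

### Previous results

* Positive Lebesgue measure implies non-empty interior under the open set condition (Schief [Sc]), and more generally under the weak separation property (Zerner [Ze, Theorem 3]). This covers the systems for which Ayer and Strichartz [AS] and Qiu [Qi] computed exact Hausdorff measures of linear Cantor sets. In those settings a Cantor set always has length zero.
* In the plane, Csörnyei, Jordan, Pollicott, Preiss and Solomyak [CJPPS] gave a parametrised family in which almost every member has positive area and empty interior. Baker and Sidorov [BS] gave an explicit planar example with infinitely many maps.
* To our knowledge the question has remained open on the line; it is stated as open in [DSSS] and [OS]. Dekking, Simon, Székely and Szekeres [DSSS] showed that the phenomenon does not occur for randomly perturbed self-similar sets. Feng and Feng [FF] proved that there is interior for almost all translations, under conditions on the ratios. Orgoványi and Simon [OS] found positive measure and empty interior for certain random sets of Mandelbrot percolation type.

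The recent solution of the exact overlaps conjecture (see [KK]) concerns dimension, and does not decide the question.

### New results

All our maps have the form
$$S_{b,j}(x)=\frac{x+j}{b},$$
with an integer *base* $b\ge2$ and a *digit* $j\in\mathbb Z^d$.

**Theorem A.** *Let $K\subset[0,1]$ be the attractor of the maps*
$$S_{b,j},\qquad b\in\{210,\,420,\,630,\,1050\},\qquad 0\le j<\tfrac{209}{210}\,b .$$
*Then $K$ is a Cantor set and $\mathcal L(K)\ge 46/49$. Moreover, for explicit rational probabilities, the self-similar measure on $K$ is absolutely continuous with density in $L^2$.*

Two contraction ratios already suffice, in every dimension. For integers $2\le m<n$, let $K^d_{m,n}\subset[0,1]^d$ be the attractor of the maps
$$S_{b,j},\qquad b\in\{m,n\},\qquad j\in\{0,\dots,b-2\}^d .$$
Thus we use two bases and omit the top digit of each.

**Theorem B.** *Let $d\ge1$ and $2\le m<n$.*

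1. *If $\gcd(m,n)>1$, then $K^d_{m,n}$ is a Cantor set.*
2. *If $\log m/\log n\in\mathbb Q$, then $\mathcal L(K^d_{m,n})=0$.*
3. *If $\log m/\log n\notin\mathbb Q$, then*
$$\mathcal L(K^d_{m,n})\ \ge\ 1-C_d\,\frac{(\log n)^{17}}{n},$$
*where $C_d$ depends only on $d$.*

So for large $n$ and $\gcd(m,n)>1$, the Cantor set $K^d_{m,n}$ has positive measure exactly when $m$ and $n$ are multiplicatively independent. The example in the abstract is $K^1_{2,n}$.

A measure with a continuous density has support with non-empty interior. The next theorem shows that no finite integrability exponent forces this for self-similar measures.

**Theorem C.** *For every $r<\infty$ there is an absolutely continuous self-similar measure on $\mathbb R$ whose density lies in $L^r$ and whose support is a Cantor set.*

Theorem B also identifies the semigroups of integer bases for which the phenomenon occurs.

**Corollary D.** *Let $\Sigma\subset\{2,3,\dots\}$ be closed under multiplication. There is a Cantor set of positive length generated by finitely many maps $S_{b,j}$, with $b\in\Sigma$ and $j\in\mathbb Z$, if and only if $\Sigma$ contains two multiplicatively independent integers.*

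### The mechanism

A point $x$ lies in the attractor if it can be multiplied by a sequence of bases, modulo $1$, without ever producing a forbidden digit. Multiplications commute. With $k$ multiplicatively independent bases, the possible positions are therefore indexed by $\mathbb N^k$, where $\mathbb N=\{0,1,\dots\}$. Membership in the attractor becomes an oriented percolation problem on $\mathbb N^k$, in an environment determined by $x$.

If $k\ge2$ and few digits are forbidden, most $x$ should percolate. On the other hand, if all bases have a common factor $q$, then near a rational with denominator $q^M$ all paths are blocked at once. This gives a dense set of gaps.

The difficulty is that the environment is strongly dependent. Section 3 handles this with weights for which any two paths behave exactly as in an independent environment. Section 4 handles two bases by a decoupling inequality and a multiscale argument. Theorem A needs only Sections 2, 3.1 and 3.2.

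Throughout, $\{x\}$ denotes the coordinatewise fractional part and $v_p$ the $p$-adic valuation.

## 2. A common factor creates gaps

**Lemma 1.** *Consider finitely many maps $S_{b,j}$ on $\mathbb R^d$, each with $j\in\{0,\dots,b-2\}^d$. Suppose that all the bases are divisible by an integer $q\ge2$. Then the attractor $K$ is a single point or a Cantor set.*

*Proof.* First let $d=1$, and let $n$ be the largest base. Each map sends $[0,1]$ into $[0,1-1/n]$, so
$$K\subset[0,1-1/n]. \tag{1}$$
We claim that for all $k\in\mathbb Z$ and $M\ge1$,
$$K\cap\big(kq^{-M}-n^{-M-1},\ kq^{-M}\big)=\emptyset .$$

Suppose that $x=kq^{-M}-\delta\in K$ with $0<\delta<n^{-M-1}$. Iterating the equation for $K$ gives $x=(y+J)/Q$, where $y\in K$, $J\in\mathbb Z$, and $Q$ is a product of $M$ bases. Since $q^M\mid Q$ and $Q\le n^M$, we have
$$y\equiv-Q\delta\pmod 1,\qquad 0<Q\delta<1/n .$$
This contradicts (1) and proves the claim. The numbers $kq^{-M}$ are dense, so $K$ contains no interval.

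For general $d$, each coordinate projection of $K$ is the attractor of a one-dimensional system of the same kind. Hence $K$ lies in a product of totally disconnected sets. Finally, a self-similar set with at least two points has no isolated point. ∎

This proves Theorem B(1), and shows that the set in Theorem A is a Cantor set.

## 3. Absolutely continuous measures on Cantor sets

We use the second moment method for oriented percolation and directed polymers; see [CD] and [Bo]. The new ingredient is a choice of weights that makes the second moment exactly computable in our dependent environment. All integrals in this section are over $[0,1)$.

### 3.1. The weights

Let $\mathcal P$ be a finite set of primes, with product $P$. Let $n_1,\dots,n_4$ be multiplicatively independent integers, each having $\mathcal P$ as its set of prime divisors. For $p\in\mathcal P$ and $j\in\mathbb Z$ put
$$u_p(j)=\begin{cases}1,& p\mid j+1,\\[2pt] -1/(p-1),&\text{otherwise,}\end{cases}$$
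and define
$$g(x)=\prod_{p\in\mathcal P}u_p(\lfloor Px\rfloor),\qquad w(x)=1-g(x).$$
The product is a shifted and normalised Ramanujan sum. The function $w$ is $1$-periodic and constant on each interval $[j/P,(j+1)/P)$. It satisfies
$$0\le w\le 2,\qquad w(x)=0\iff \{x\}\ge 1-1/P. \tag{2}$$

For a $1$-periodic function $h$, write
$$T_ph(y)=\frac1p\sum_{i=0}^{p-1}h(y+i/p).$$
Over a period, $u_p$ has mean $0$ and mean square $1/(p-1)$. As $i$ varies, the integer $\lfloor P(y+i/p)\rfloor=\lfloor Py\rfloor+iP/p$ runs through all residues modulo $p$. It stays fixed modulo the other primes in $\mathcal P$. Therefore
$$T_pg=0,\qquad T_pw=1,\qquad T_p(g^2)\le\frac1{p-1}\qquad(p\in\mathcal P). \tag{3}$$
By the Chinese remainder theorem,
$$\int w=1,\qquad \theta:=\int w^2=1+\prod_{p\in\mathcal P}\frac1{p-1}. \tag{4}$$

For $b\in\{n_1,\dots,n_4\}$ and $0\le j<b$, give $S_{b,j}$ the probability
$$\pi_{b,j}=\frac{w(j/b)}{4b}.$$
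Since $P\mid b$, the function $w$ is constant on $[j/b,(j+1)/b)$. So these probabilities sum to $1$. By (2), $\pi_{b,j}>0$ exactly when $j<(1-1/P)b$.

Discard the maps of probability zero, and let $\mu$ be the resulting self-similar measure. By Lemma 1, its support is a Cantor set.

Let $b_1,b_2,\dots$ be independent and uniform on $\{n_1,\dots,n_4\}$. Put $Q_0=1$, $Q_t=b_1\cdots b_t$, and
$$f_L(x)=\mathbb E\prod_{t=0}^{L-1}w(Q_tx).$$
Then $f_0=1$ and
$$f_{L+1}(x)=\tfrac14\sum_b w(x)f_L(bx).$$
This recursion says that the measures $f_L\,dx$ on $[0,1)$ are the iterates of Lebesgue measure under $\nu\mapsto\sum\pi_{b,j}(S_{b,j})_*\nu$. They converge weakly to $\mu$ [Hu]. By weak compactness in $L^r$, for $1<r<\infty$,
$$\sup_L\|f_L\|_r\le C\quad\Longrightarrow\quad \mu=f\,dx\ \text{ with }\ \|f\|_r\le C. \tag{5}$$

### 3.2. The second moment

**Lemma 2.** *Let $h$ and $F$ be bounded, measurable and $1$-periodic. Let $Q$ be a positive integer and $p$ a prime. If $F$ has period $p^{-v_p(Q)-1}$, then*
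$$\int h(Qx)F(x)\,dx=\int (T_ph)(Qx)\,F(x)\,dx .$$

*Proof.* Replace $x$ by $x+i\,p^{-v_p(Q)-1}$ and average over $0\le i<p$. The function $F$ is unchanged, while $Qx$ is shifted through all multiples of $1/p$ modulo $1$. ∎

Call a finite set $C$ of positive integers a *chain* if

* all prime factors of its elements lie in $\mathcal P$, and
* $PQ\mid Q'$ whenever $Q<Q'$ both belong to $C$.

Every set $\{Q_0,\dots,Q_{L-1}\}$ is a chain. Write $W_C(x)=\prod_{Q\in C}w(Qx)$.

**Lemma 3.** *For any two chains $C$ and $C'$,*
$$\int W_C\,W_{C'}=\theta^{\#(C\cap C')}.$$

*Proof.* We use induction on $\#C+\#C'$. The case of two empty chains is trivial. If exactly one chain is non-empty, Lemma 2 and (3), with any $p\in\mathcal P$, let us delete its least element without changing the integral. Otherwise let $Q=\min C$ and $Q'=\min C'$.

Suppose that $Q\ne Q'$. Some $p\in\mathcal P$ has $v_p(Q)\neq v_p(Q')$, and by symmetry we may assume $v_p(Q)<v_p(Q')$. Then every element of $C'$ and of $C\setminus\{Q\}$ is divisible by $p^{v_p(Q)+1}$. By Lemma 2 and (3), deleting $Q$ from $C$ does not change the integral. It does not change $C\cap C'$ either.

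Suppose that $Q=Q'$. The factor $w(Qx)^2$ depends only on $\lfloor P\{Qx\}\rfloor$. All other factors depend only on $\{PQx\}$. These two random variables are independent under Lebesgue measure. So deleting $Q$ from both chains divides the integral by $\theta$. ∎

Let $(Q'_t)$ be an independent copy of $(Q_t)$, and put
$$N=\#\{t\ge0:\ Q_t=Q_t'\}.$$
By multiplicative independence, $Q_s=Q'_t$ forces $s=t$. Hence Lemma 3 gives
$$\|f_L\|_2^2\le\mathbb E\,\theta^N. \tag{6}$$

**Lemma 4.** *For $1\le\lambda<3/2$ we have $\mathbb E\lambda^N\le\lambda/(3-2\lambda)$.*

*Proof.* Let $M_t=\max_Q\mathbb P(Q_t=Q)$. This is the largest multinomial probability for $t$ trials with four equally likely outcomes. It is non-increasing in $t$, and
$$(M_0,M_1,M_2,M_3)=\big(1,\tfrac14,\tfrac18,\tfrac3{32}\big).$$
By Stirling's formula, $k!=\sqrt{2\pi k}\,(k/e)^ke^{\varepsilon_k}$ with $\varepsilon_k$ positive and decreasing. Thus, for $s\ge1$,
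$$M_{4s}=\frac{(4s)!}{(s!)^4\,4^{4s}}\le 2(2\pi s)^{-3/2}.$$
Since $\mathbb P(Q_t=Q_t')\le M_t$, we get
$$G:=\mathbb EN\le\frac{47}{32}+\frac{8\,\zeta(3/2)}{(2\pi)^{3/2}}<3 .$$

The variable $N$ counts the visits of the random walk $Q_t/Q_t'$ to its starting point. It is therefore geometric on $\{1,2,\dots\}$ with mean $G$. Hence
$$\mathbb E\lambda^N=\frac{\lambda}{1-(G-1)(\lambda-1)}\le\frac{\lambda}{3-2\lambda}.\qquad∎$$

**Proof of Theorem A.** Take $\mathcal P=\{2,3,5,7\}$ and
$$(n_1,n_2,n_3,n_4)=210\cdot(1,2,3,5).$$
These integers are multiplicatively independent. Indeed, if $\prod n_i^{a_i}=1$, the prime $7$ gives $\sum a_i=0$, and then $2^{a_2}3^{a_3}5^{a_4}=1$.

The support of $\mu$ is the set $K$ of the theorem, and $\theta=49/48$ by (4). By (5), (6) and Lemma 4, we have $\mu=f\,dx$ with $\|f\|_2^2\le49/46$. By the Cauchy–Schwarz inequality,
$$1=\Big(\int_Kf\Big)^2\le\frac{49}{46}\,\mathcal L(K).\qquad∎$$

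### 3.3. Proof of Theorem C

We may assume that $r\ge2$ is an integer. Put $R=\binom r2$ and $\ell=3R+1$. Choose primes $p_1<\dots<p_\ell$ so large that
$$\eta:=1+\frac{2^r}{p_1-1}\quad\text{satisfies}\quad\eta^R<\frac32 .$$
Let $\mathcal P=\{p_1,\dots,p_\ell\}$ and
$$n_i=\prod_{k=1}^{\ell}p_k^{\,k^{i-1}}\qquad(i=1,2,3,4).$$
Then
$$v_{p_k}\big(n_1^{a_1}n_2^{a_2}n_3^{a_3}n_4^{a_4}\big)=a_1+a_2k+a_3k^2+a_4k^3 .$$

Two different exponent vectors give the same valuation for at most three values of $k$. In particular the $n_i$ are multiplicatively independent, so Section 3.1 applies. Moreover, any collection of at most $r$ distinct products of the $n_i$ has pairwise distinct $p$-adic valuations for some $p\in\mathcal P$.

Since $|g|\le1$, the binomial theorem gives $w^e\le1-eg+2^rg^2$ for integers $1\le e\le r$. By (3),
$$T_p(w^e)\le\eta\qquad(p\in\mathcal P).$$

Let $C_1,\dots,C_r$ be chains consisting of products of the $n_i$. Let $J$ be the number of integers that lie in at least two of them. We claim that
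$$\int W_{C_1}\cdots W_{C_r}\le\eta^{J}. \tag{7}$$

To see this, consider the least elements of the non-empty chains, and choose $p$ that separates their distinct values. Let $Q$ be the one with the smallest $p$-adic valuation. Every other integer in $\bigcup_i C_i$ has strictly larger valuation.

If $Q$ lies in exactly $e$ chains, Lemma 2 replaces $w(Qx)^e$ by $T_p(w^e)(Qx)$. This equals $1$ if $e=1$, and is at most $\eta$ otherwise. All remaining factors are non-negative. Deleting $Q$ and repeating proves (7).

Now take $r$ independent copies of $(Q_t)$, and let $N_{ij}$ count the meetings of copies $i$ and $j$. By (7), Hölder's inequality and Lemma 4,
$$\|f_L\|_r^r\le\mathbb E\prod_{i<j}\eta^{N_{ij}}\le\mathbb E\,\eta^{RN}<\infty .$$
By (5), $\mu$ has a density in $L^r$. Its support is a Cantor set by Section 3.1. ∎

## 4. Percolation for two commuting multiplications

Identify $\mathbb T^d$ with $[0,1)^d$. For a positive integer $W$, a *$W$-grid set* is a union of cubes $(j+[0,1)^d)/W$ with $j\in\{0,\dots,W-1\}^d$.

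Fix multiplicatively independent integers $A,B\ge2$ and an $AB$-grid set $E$. Put
$$\Lambda=\lceil\log_2(AB)\rceil,\qquad\kappa=5\Lambda^2,\qquad Q(z)=A^{z_1}B^{z_2}\quad(z\in\mathbb N^2).$$
Let $x$ be uniform on $\mathbb T^d$. Call the site $z\in\mathbb N^2$ *closed* if $Q(z)x\in E$. An *oriented path* starts at $(0,0)$ and has steps $(1,0)$ or $(0,1)$. Distances between sites are taken in the supremum norm $|\cdot|$.

**Proposition 5.** *With probability at least $1-c_d\Lambda^8\mathcal L(E)$, there is an infinite oriented path with no closed site. Here $c_d$ depends only on $d$.*

We sort the closed sites into well separated clusters of increasing size, in the manner of Gács [Ga] and of Durand, Romashchenko and Shen [DRS]. The following lemma takes the place of independence.

### 4.1. Decoupling

For $\rho\in\mathbb N$, call an event *$(z,\rho)$-local* if it is determined by which sites within distance $\rho$ of $z$ are closed.

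**Lemma 6.** *Let $\mathcal E$ be $(z,\rho)$-local and let $\mathcal E'$ be $(z',\rho)$-local. If $|z-z'|\ge\kappa(\rho+1)$, then*
$$\mathbb P(\mathcal E\cap\mathcal E')\le2^d\,\mathbb P(\mathcal E)\,\mathbb P(\mathcal E').$$

*Proof.* Define $y\in\mathbb N^2$ by $y_i=\max(z_i-\rho,0)$, and define $y'$ likewise. Every site within distance $\rho$ of $z$ lies in $y+\{0,\dots,2\rho\}^2$. Hence, with $W=(AB)^{2\rho+1}$, there are $W$-grid sets $F$ and $F'$ such that
$$\mathcal E=\{Q(y)x\in F\},\qquad\mathcal E'=\{Q(y')x\in F'\}.$$
Multiplication by a positive integer preserves $\mathcal L$. So these events have probabilities $\mathcal L(F)$ and $\mathcal L(F')$.

Write $Q(y)/Q(y')=U/V$ in lowest terms. By multiplicative independence, there are primes $p,q$ for which the matrix
$$\begin{pmatrix}v_p(A)&v_p(B)\\ v_q(A)&v_q(B)\end{pmatrix}$$
is non-singular. Its entries are integers in $[0,\Lambda]$, so the entries of its inverse have modulus at most $\Lambda$. It maps $y-y'$ to $(v_p(U/V),v_q(U/V))$. Therefore
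$$2\Lambda\log_2\max(U,V)\ \ge\ |y-y'|\ \ge\ \kappa(\rho+1)-\rho\ \ge\ 2\Lambda^2(2\rho+1).$$
Thus $\max(U,V)\ge W$. By symmetry, assume $V\ge W$.

Removing the common factor of $Q(y)$ and $Q(y')$ gives
$$\mathbb P(\mathcal E\cap\mathcal E')=\int_{\mathbb T^d}1_F(Ux)\,1_{F'}(Vx)\,dx .$$
Replace $x$ by $x+j/V$ and average over $j\in\{0,\dots,V-1\}^d$. The point $Vx$ is unchanged. Since $\gcd(U,V)=1$, the point $Ux$ runs through a coset of $(V^{-1}\mathbb Z/\mathbb Z)^d$.

A cube of side $1/W$ contains at most $(V/W+1)^d\le(2V/W)^d$ points of this coset. So the average of $1_F$ over the coset is at most $2^d\mathcal L(F)$, and the lemma follows. ∎

### 4.2. The hierarchy of closed sites

Define scales by
$$r_0=\kappa,\qquad R_k=2^{k+6}r_k,\qquad r_{k+1}=2\kappa R_k .$$
Let $X_0$ be the set of closed sites, and put
$$X_{k+1}=\{z\in X_k:\ r_k\le|z-z'|\le R_k\ \text{ for some }z'\in X_k\}.$$

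**Lemma 7.** *With probability at least $1-c_d\Lambda^8\mathcal L(E)$,*
$$X_k\cap[0,R_k]^2=\emptyset\qquad\text{for all }k\ge0. \tag{8}$$

*Proof.* By induction, the event $\{z\in X_k\}$ is $(z,\rho_k)$-local, where $\rho_k=\sum_{j<k}R_j$. We have $\kappa(\rho_k+1)\le r_k$. This is an equality for $k=0$, and it follows from $\rho_k+1\le2R_{k-1}$ for $k\ge1$.

Let $\alpha_k=\sup_z\mathbb P(z\in X_k)$, so that $\alpha_0=\mathcal L(E)$. There are at most $9R_k^2$ sites within distance $R_k$ of a given site. Lemma 6 gives
$$\alpha_{k+1}\le9\cdot2^dR_k^2\,\alpha_k^2 .$$
Put
$$\tau_k=9\cdot2^d\cdot4^{k+9}\kappa^2R_k^2\,\alpha_k .$$
Since $R_{k+1}=2^{k+8}\kappa R_k$, the recursion becomes $\tau_{k+1}\le\tau_k^2$.

If $\tau_0\le1/2$, the probability that (8) fails is at most
$$\sum_k4R_k^2\alpha_k\le\sum_k\tau_k\le\sum_k\tau_0^{2^k}\le2\tau_0 .$$
If $\tau_0>1/2$, the bound $2\tau_0$ is trivial. Finally, $\tau_0=9\cdot2^d\cdot4^{15}\kappa^4\mathcal L(E)$ and $\kappa^4=625\Lambda^8$. ∎

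### 4.3. Constructing the path

The next lemma is deterministic. Together with Lemma 7, it proves Proposition 5.

**Lemma 8.** *If (8) holds, there is an infinite oriented path avoiding $X_0$.*

*Proof.* By König's lemma, it suffices to find such a path of any given finite length $T$. Choose $k_0$ with $R_{k_0}\ge T$.

*Clusters.* Let $Y_k=X_k\setminus X_{k+1}$. The distance between two points of $Y_k$ is either less than $r_k$ or greater than $R_k$. Since $2r_k\le R_k$, the relation $|z-z'|<r_k$ is an equivalence relation on $Y_k$.

Choose one point in each class and call it a *$k$-centre*. Distinct $k$-centres are more than $R_k$ apart. By (8), each is more than $R_k$ from the origin.

*Coordinates.* Put $t(z)=z_1+z_2$ and $s(z)=(z_1-z_2)/2$. Then
$$|z-z'|=\tfrac12|t(z)-t(z')|+|s(z)-s(z')| .$$
For a $\frac12$-Lipschitz function $\varphi:[0,\infty)\to\mathbb R$, put $D_\varphi(z)=s(z)-\varphi(t(z))$. The last identity gives
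$$|D_\varphi(z)-D_\varphi(z')|\le|z-z'|, \tag{9}$$
$$|z-z'|\le|t(z)-t(z')|+|D_\varphi(z)|+|D_\varphi(z')| . \tag{10}$$

*Bending a curve around the clusters.* Start with $\varphi_{k_0}=0$. For $k=k_0-1,\dots,0$, we construct $\varphi_k$ such that

* (a) $\varphi_k(0)=0$ and $\varphi_k$ is $2^{-k-1}$-Lipschitz;
* (b) $\|\varphi_k-\varphi_{k+1}\|_\infty\le4r_k$;
* (c) $|D_{\varphi_k}(z)|\ge r_k$ for all $z\in Y_k$.

Suppose that $\varphi_{k+1}$ is given, and write $D=D_{\varphi_{k+1}}$. Call a $k$-centre $c$ *near* if $|D(c)|<2r_k$. By (10), the $t$-coordinates of two near centres differ by more than $R_k-4r_k\ge R_k/2$. The same holds for a near centre and the origin, where $D$ vanishes.

For each near centre $c$, define the tent function
$$\psi_c(t)=4r_k\max\Big(0,\ 1-\frac{4|t-t(c)|}{R_k}\Big).$$
These tents have disjoint supports and vanish at $0$. Their Lipschitz constant is $16r_k/R_k=2^{-k-2}$. Hence
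$$\varphi_k=\varphi_{k+1}+\sum_{c\text{ near}}\psi_c$$
satisfies (a) and (b).

By (9), property (c) follows once we show that $|D_{\varphi_k}(c)|\ge2r_k$ for every $k$-centre $c$. There are three cases.

* If $c$ is near, then $D_{\varphi_k}(c)=D(c)-4r_k<-2r_k$.
* If $c$ is not near and all tents vanish at $t(c)$, then $|D_{\varphi_k}(c)|=|D(c)|\ge2r_k$.
* Otherwise $c$ is not near, and $|t(c)-t(c')|\le R_k/4$ for some near centre $c'$. By (10), $|D(c)|>3R_k/4-2r_k\ge6r_k$. By (b), $|D_{\varphi_k}(c)|\ge2r_k$.

This completes the construction. Since $r_{j+1}\ge128r_j$, properties (b) and (c) give
$$|D_{\varphi_0}(z)|\ \ge\ r_k-4\sum_{j<k}r_j\ \ge\ \frac{r_k}2\ >\ 1\qquad(z\in Y_k,\ k<k_0). \tag{11}$$

*Rounding to a path.* For integers $0\le t\le T$, put
$$a_t=\lfloor t/2+\varphi_0(t)\rfloor,\qquad z^{(t)}=(a_t,\ t-a_t).$$
By (a), $a_0=0$ and $a_{t+1}-a_t\in\{0,1\}$. So $(z^{(t)})$ is an oriented path.

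We have $|D_{\varphi_0}(z^{(t)})|<1$, so by (11) the path avoids $Y_k$ for every $k<k_0$. It lies in $[0,R_{k_0}]^2$, so by (8) it avoids $X_{k_0}$. These sets together make up $X_0$. ∎

## 5. Proofs of Theorem B and Corollary D

Part (1) of Theorem B was proved in Section 2.

**Proof of Theorem B(2).** By projecting to a coordinate, it suffices to treat $d=1$. Write $m=q^u$ and $n=q^v$, with integers $q\ge2$ and $1\le u<v$.

Let $x\in K^1_{m,n}$. Following a coding of $x$ and using (1), we find integers $0=k_0<k_1<\cdots$ such that
$$k_{i+1}-k_i\le v,\qquad\{q^{k_i}x\}\le1-q^{-v}.$$
Suppose that the base-$q$ expansion of $x$ contains $2v$ consecutive digits $q-1$. Then some $\{q^{k_i}x\}$ begins with $v+1$ such digits, which contradicts the second inequality. Almost every real number contains such a block, so $K^1_{m,n}$ is a null set. ∎

**Proof of Theorem B(3).** For $b\in\{m,n\}$, call the *$b$-step* $y\mapsto\{by\}$ *legal* at $y$ if $y\in[0,1-1/b)^d$. In that case $y=S_{b,j}(\{by\})$ for the permitted digit $j=\lfloor by\rfloor$. So a point from which there is an infinite sequence of legal steps belongs to $K^d_{m,n}$.

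Put
$$H=\lceil3^d\log n\rceil,\qquad A=n^H,\qquad B=mn^H .$$
Then $A$ and $B$ are multiplicatively independent. Call $y\in\mathbb T^d$ *good* if

* (i) the $n$-step is legal at $\{n^iy\}$ and at $\{mn^iy\}$ for every $0\le i<H$, and
* (ii) the $m$-step is legal at $\{n^iy\}$ for some $0\le i<H$.

From a good $y$ we can reach both $\{Ay\}$ and $\{By\}$ by legal steps. To reach $\{Ay\}$, take $H$ $n$-steps. To reach $\{By\}$, choose $i$ as in (ii) and take $i$ $n$-steps, one $m$-step, and then $H-i$ $n$-steps.

Let $E$ be the set of points that are not good. It is a $B$-grid set, and hence an $AB$-grid set. We now bound its measure.

Condition (i) fails on a set of measure at most $2dH/n$. For (ii), the digit vectors $\lfloor n\{n^iy\}\rfloor$, $0\le i<H$, are independent and uniform. If all entries of the $i$-th vector are less than $\lfloor n/2\rfloor$, then $\{n^iy\}\in[0,1/2)^d$, and the $m$-step is legal there. For each $i$ this has probability at least $3^{-d}$. So (ii) fails on a set of measure at most $(1-3^{-d})^H\le1/n$.

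Altogether,
$$\mathcal L(E)\le\frac{2dH+1}{n}=O_d\Big(\frac{\log n}{n}\Big),\qquad\Lambda=\lceil\log_2(AB)\rceil=O_d\big((\log n)^2\big).$$

Apply Proposition 5. For every $x$ outside a set of measure $O_d((\log n)^{17}/n)$, there is an infinite oriented path along which every point $\{Q(z)x\}$ is good. Each edge of this path can be realised by legal steps. Hence $x\in K^d_{m,n}$. ∎

**Proof of Corollary D.** Suppose that $a<c$ in $\Sigma$ are multiplicatively independent. Then $m=(a^2c)^k$ and $n=(ac^2)^k$ lie in $\Sigma$, are multiplicatively independent, and have a common factor. For large $k$, Theorem B shows that $K^1_{m,n}$ is a Cantor set of positive length.

Conversely, suppose that no two elements of $\Sigma$ are multiplicatively independent. Then any finitely many bases in $\Sigma$ are powers of a single integer $q$. If $S$ and $S'$ are compositions of the maps, then $S^{-1}S'(x)=q^kx+t$ with $k\in\mathbb Z$, and $t\in\mathbb Z$ whenever $k=0$.

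So the identity is isolated among the maps $S^{-1}S'$, which is the weak separation property. By [Ze, Theorem 3], an attractor with this property and with positive Lebesgue measure has non-empty interior. It is therefore not a Cantor set. ∎

## 6. Remaining questions

Our systems have at least two contraction ratios. They also have exact overlaps, because the maps $S_{b,0}$ commute. We do not know whether a Cantor set of positive length can be generated by similarities with a single contraction ratio, or by a system without exact overlaps.
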